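\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\vre}{\varepsilon}
\newcommand{\Db}{\overline{D}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\title[Rel flows in all directions]{On the ergodic theory of Rel flows in all directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

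\begin{document}

\begin{abstract}
A Rel vector field on a stratum of translation surfaces moves each singularity with its own constant planar velocity. Chaika and Weiss proved that the resulting flow is ergodic, and indeed mixing of all orders, when the relative velocities are all parallel. We remove this restriction from their ergodicity theorem: on every component of every stratum without marked points, every nonzero Rel vector field generates a weakly mixing flow. We extend their dichotomy for $\SL_2(\R)$-orbit-closures to all Rel vector fields in the same way, and we prove weak mixing on these strata for all unipotent flows obtained by combining $\SL_2(\R)$ with Rel. Strong mixing in the new directions remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be a connected component of a stratum of area-one translation surfaces with $k\ge 2$ labeled singularities $\xi_1,\dots,\xi_k$, let $m_\HH$ be its Masur--Veech probability measure, and let $G=\SL_2(\R)$. Give each singularity $\xi_i$ a velocity $v_i\in\R^2$, and let the singularities travel at these velocities while the holonomies of closed curves stay fixed. Only the differences $v_j-v_i$ matter, so we view $v=(v_1,\dots,v_k)$ as an element of the \emph{Rel space} $\RR=(\R^2)^k/\R^2$. We obtain the \emph{Rel flow} $\Rel_{tv}$, which is the straight-line flow in direction $v$ on the leaves of the Rel foliation. Singularities may collide, but almost every trajectory exists for all time, and the flow preserves $m_\HH$. This paper determines which of these flows are ergodic.

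Call $v$ \emph{collinear} if the points $v_1,\dots,v_k$ lie on a line. After a rotation such a vector moves the singularities horizontally, and its flow is a \emph{real Rel flow}. Chaika and Weiss \cite{CW} proved that, in the absence of marked points, real Rel flows are mixing of all orders. The collinear vectors form a cone of dimension $k$ in the $(2k-2)$-dimensional space $\RR$, so they have measure zero as soon as $k\ge3$. Our first result covers every direction.

\begin{thm}\label{thm: strata}
Let $\HH$ be a connected component of $\HH(a_1,\dots,a_k)$, where $k \ge 2$ and all $a_i>0$. For every nonzero $v\in\RR$, the flow $\Rel_{tv}$ on $(\HH,m_\HH)$ is weakly mixing. In particular, the flow and each of its nontrivial elements are ergodic.
\end{thm}

Strata with marked points are treated in Theorem \ref{thm: marked}, which gives a necessary and sufficient condition on $v$.

The earliest results in this area concern the Rel foliation as a whole. Its ergodicity was proved by McMullen \cite{McM} for the principal strata in genus two and three, by Calsamiglia, Deroin and Francaviglia \cite{CDF} and Hamenst\"adt \cite{Ham} for all principal strata, and by Winsor \cite{W1} for all connected strata with at least two zeros. Winsor \cite{W2} then found dense trajectories for real Rel flows. The theorem of Chaika and Weiss was originally conditional on a measure classification for products of strata, which Brown, Eskin, Filip and Rodriguez Hertz have since supplied \cite[\S1.3]{BEFR}. To our knowledge, on these strata ergodicity was not known for any non-collinear $v$.

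Two things go wrong outside the collinear cone. First, the argument of \cite{CW} rests on the fact that the upper triangular subgroup of $G$ normalizes a real Rel flow. If $v$ is not collinear, three of the $v_i$ span a triangle of nonzero area. The group $G$ preserves this area, so only $\pm\mathrm{Id}$ preserve the line $\R v$. Second, although Rel vector fields commute, their flows in general do not, because two paths in a leaf may pass on opposite sides of a collision. There is no action of the group $\RR$, and so the usual spectral argument does not lead from ergodicity of the foliation to ergodicity of even one of its directions.

Our results extend to orbit-closures. By Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, a $G$-orbit-closure $\LL\subset\HH$ is linear in period coordinates and carries a natural ergodic probability measure $m_\LL$. Here marked points are allowed. Put $Z=\R^k/\R(1,\dots,1)$, so that $\RR=Z\otimes\R^2$. The Rel vectors tangent to $\LL$ form a subspace $\RR_\LL=Z_\LL\otimes\R^2$. A subspace $Z_1\subset Z_\LL$ has a \emph{complexification} $\RR_1=Z_1\otimes\R^2$, which defines a foliation of $\LL$ with leaves $\RR_1(q)$. With $e_1,e_2$ the standard basis of $\R^2$, we write
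\begin{equation}\label{eq: v}
v=z_1\otimes e_1+z_2\otimes e_2,\qquad Z_v=\spa(z_1,z_2),\qquad \RR_v=Z_v\otimes\R^2 .
\end{equation}
Thus $v$ is collinear exactly when $\dim Z_v\le1$. The main result extends the dichotomy of \cite[Thm.~1.2]{CW} to all of $\RR_\LL$.

\begin{thm}\label{thm: general}
Let $\LL$ be a $G$-orbit-closure and let $v\in\RR_\LL$ be nonzero. Exactly one of the following holds.
\begin{enumerate}
\item The flow $\Rel_{tv}$ on $(\LL,m_\LL)$ is weakly mixing.
\item There is a subspace $Z_1$ with $Z_v\subset Z_1\subset Z_\LL$ such that all leaves of its complexification $\RR_1$ are closed, and for $m_\LL$-a.e.\ $q$ the leaf $\RR_1(q)$ has finite volume and is the closure of $\{\Rel_{tv}(q):t\in\R\}$.
\end{enumerate}
\end{thm}

In case (2) each leaf of $\RR_v$ lies in a closed leaf of $\RR_1$, which has smaller dimension than $\LL$. Hence:

\begin{cor}
If the foliation of $\LL$ defined by $\RR_v$ has a dense leaf, then $\Rel_{tv}$ is weakly mixing on $(\LL,m_\LL)$.
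\end{cor}

Both theorems are deduced from the real case by means of the following statement. It says that the Mautner phenomenon for $G\ltimes\RR_\LL$ holds for Rel flows, even though this group does not act.

\begin{thm}\label{thm: eigen}
Let $\LL$ be a $G$-orbit-closure and let $v\in\RR_\LL$. Every eigenfunction $f\in L^2(m_\LL)$ of the flow $\Rel_{tv}$ is invariant under $\Rel_w$ for all $w\in\RR_v$. In particular, the only eigenvalue is $0$, and the ergodic decomposition of $\Rel_{tv}$ depends only on $Z_v$.
\end{thm}

To prove it, we observe that the horocycle flow conjugates all the flows in the pencil $v+s\,z_2\otimes e_1$, $s\in\R$, to each other. A single eigenfunction therefore yields eigenfunctions, with the same eigenvalue, for an interval of directions in a two-dimensional foliation. To these we apply a foliated analogue of the theorem of Kerckhoff, Masur and Smillie \cite{KMS} on almost every direction, Theorem \ref{thm: pencil}. The method of proof of that analogue is not ours. It is adapted from OpenAI's work on irrational triangular billiards \cite{O1,O2}. It uses angular Fourier modes, as in Guillemin and Kazhdan \cite{GK}, and the Cauchy--Riemann identity of Forni \cite{Fo}, with which Forni and Moll \cite[\S4.1]{FM} had treated invariant functions of Sobolev class $H^1$ on flat surfaces. We give a complete proof in the form needed here.

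The argument also applies to flows that leave the Rel leaves. For $A\in\mathfrak{sl}_2(\R)$ and $v\in\RR$, let $(A,v)$ be the vector field given in period coordinates by $\dot x=Ax+v$. We call it \emph{unipotent} if $A$ is nilpotent, allowing $A=0$.

\begin{thm}\label{thm: unipotent}
Let $\HH$ be as in Theorem \ref{thm: strata}. Every nonzero unipotent vector field $(A,v)$ generates a weakly mixing flow on $(\HH,m_\HH)$.
\end{thm}

The strongest extension of \cite{CW} one could ask for is that every nonzero $v$ gives a flow on $\HH$ which is mixing of all orders. We do not prove this. For non-collinear $v$ we obtain mixing of all orders only outside a set of times of density zero, in the sense of \eqref{eq: density}, and we do not know whether these flows are mixing.

\subsection{Outline}
In \S\ref{sec: prelims} we recall what is needed about strata and state the results of \cite{CW} that we use. In \S\ref{sec: ergodic} we discuss measure-preserving flows of incomplete vector fields. The analytic part of the proof is in \S\ref{sec: pencil}. We prove Theorem \ref{thm: eigen} in \S\ref{sec: Mautner}, Theorems \ref{thm: strata} and \ref{thm: general} in \S\ref{sec: main}, and Theorem \ref{thm: unipotent} in \S\ref{sec: unipotent}.

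\section{Preliminaries about translation surfaces}\label{sec: prelims}

\subsection{Strata, orbit-closures}
We follow the conventions of \cite[\S2]{CW}; see also \cite{BSW}. Let $S$ be the underlying surface and $\Sigma=\{\xi_1,\dots,\xi_k\}$. Period coordinates identify $\HH$ locally with the area-one hypersurface in $H^1(S,\Sigma;\R)\otimes\R^2$, and $G$ acts through the factor $\R^2$. We write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
u^-_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
By \cite{EM,EMM}, each local branch of an orbit-closure $\LL$ is the area-one locus in a subspace $W\otimes\R^2$, where $W\subset H^1(S,\Sigma;\R)$, and $m_\LL$ is induced by Lebesgue measure on these subspaces. We regard $m_\LL$ as a measure on $\HH$.

The orbifold $\HH$ has a finite manifold cover, given by a torsion-free subgroup of finite index in the mapping class group. The $G$-action, and all measures, functions and vector fields considered below, lift to this cover. A function is invariant, or is an eigenfunction, exactly when its lift is. We may therefore treat $\HH$ as a manifold when we apply the results of \S\S\ref{subsec: tame}--\ref{sec: Mautner}.

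\subsection{Rel vector fields}
A vector $v\in\RR$ is identified with the cohomology class taking the value $v_j-v_i$ on every path from $\xi_i$ to $\xi_j$. In this way $\RR$ becomes the kernel of $H^1(S,\Sigma;\R^2)\to H^1(S;\R^2)$, and $Z_\LL=Z\cap W$. Since the singularities are labeled, changes of chart fix $\RR$ pointwise. The vector fields $(A,v)$ are thus globally defined, and
\begin{equation}\label{eq: conj}
g_*(A,v)=(gAg^{-1},gv)\qquad(g\in G).
\end{equation}
The fields $(A,v)$ and $(0,w)$ commute when $Aw=0$. The local flow of $(0,v)$ is $\Rel_{tv}$.

If $v\in\RR_\LL$, the local flow of $(A,v)$ is given in charts by maps $x\mapsto e^{tA}x+w(t)$ with $w(t)\in\RR_\LL$. These maps preserve Lebesgue measure on $W\otimes\R^2$. They also preserve the area of a surface, which depends only on absolute periods. Hence the local flow preserves $m_\LL$.

For $z\in Z$ we abbreviate $\Rel_{z\otimes e_1}$ to $\Rel_z$. On the set of surfaces without horizontal saddle connections, which has full $m_\LL$-measure, these maps are everywhere defined and form an action of $Z$ commuting with $\{u_s\}$; see \cite[\S2.2]{CW}.

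\subsection{Short saddle connections}
Let $\sys(q)$ be the length of the shortest saddle connection on $q$. It is a continuous positive function on $\HH$.

\begin{prop}\label{prop: sys}
The following hold.
\begin{itemize}
\item[(i)] For each $\vre>0$ the set $\{\sys\ge\vre\}$ is compact.
\item[(ii)] For each $\LL$ there is $C_0$ such that $m_\LL(\{\sys\le\vre\})\le C_0\vre^2$ for all $\vre>0$.
\item[(iii)] Along the trajectories of $(A,v)$, the function $\sys$ is Lipschitz with constant $2\|A\|+\max_{i,j}|v_j-v_i|$.
\end{itemize}
\end{prop}

\begin{proof}
Item (i) is the standard compactness criterion for strata.

Item (ii) follows from the Siegel--Veech formula \cite{V,EMa}: for an ergodic $G$-invariant probability measure on a stratum, the mean number of saddle connections of length at most $\vre$ is $c\,\vre^2$, where $c<\infty$ depends only on the measure. (Marked points are harmless, since they can be turned into zeros by passing to branched covers of a fixed degree.)

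For (iii), $\sys$ is locally the minimum of the lengths of finitely many saddle connections. The holonomy $\gamma$ of a saddle connection from $\xi_i$ to $\xi_j$ satisfies $\dot\gamma=A\gamma+v_j-v_i$. Finally $\sys<2$, because the open ball of radius $\sys/2$ about a singularity is an embedded cone of area at most one.
\end{proof}

\subsection{Real Rel flows}
The following is contained in \cite[Thms.~1.2 and 8.1]{CW}. It is the only point at which \cite{BEFR} enters this paper.

\begin{thm}[Chaika--Weiss]\label{thm: CW}
Let $z\in Z$ be nonzero.
\begin{itemize}
\item[(a)] If there are $i,j$ with $a_i,a_j>0$ such that the $i$-th and $j$-th coordinates of $z$ differ, then $\Rel_{tz}$ is mixing of all orders on $(\HH,m_\HH)$.
\item[(b)] If $z\in Z_\LL$, then either $\Rel_{tz}$ is mixing of all orders on $(\LL,m_\LL)$, or there is a subspace $Z_1\subset Z_\LL$ containing $z$ with the following properties. All leaves of its complexification $\RR_1$ are closed, and for $m_\LL$-a.e.\ $q$ the leaf $\RR_1(q)$ has finite volume and is the closure of $\{\Rel_{tz}(q):t\in\R\}$.
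\end{itemize}
\end{thm}

\section{Preliminaries from ergodic theory}\label{sec: ergodic}

\subsection{Weak mixing, generic directions}
Let $\Phi_t$ be a measure-preserving flow on a standard probability space $(\Omega,\mu)$. Norms and inner products are those of $L^2$, and the latter are linear in the first variable. An \emph{eigenfunction} with eigenvalue $\lambda\in\R$ is a nonzero $f\in L^2(\mu)$ with $f\circ\Phi_t=e^{i\lambda t}f$ for all $t$. The flow is \emph{weakly mixing} if all its eigenfunctions are constant. In that case each $\Phi_t$ with $t\neq0$ is ergodic, and so is the product of the flow with itself. The ergodic theorem, applied to the flow and to this product, then gives
\begin{equation}\label{eq: density}
\frac1{T^r}\int_{[0,T]^r}\Big|\int f_0\prod_{j=1}^r f_j\circ\Phi_{t_j}\,d\mu-\prod_{j=0}^r\int f_j\,d\mu\Big|^2\,dt_1\cdots dt_r\ \xrightarrow[T\to\infty]{}\ 0
\end{equation}
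for all bounded measurable $f_0,\dots,f_r$.

The next lemma is well known; compare \cite{PS}.

\begin{lem}\label{lem: generic}
For a measure-preserving action of $\R^2$ on $(\Omega,\mu)$, all but countably many lines $\ell\subset\R^2$ through the origin have the same invariant functions as the whole action.
\end{lem}

\begin{proof}
Let $P_\ell$ and $P$ be the orthogonal projections onto the functions invariant under $\ell$ and under $\R^2$. For $\ell\ne\ell'$ the projections $P_\ell,P_{\ell'}$ commute, so their product is $P$. The projections $P_\ell-P$ thus have mutually orthogonal ranges. Since $L^2(\mu)$ is separable, only countably many are nonzero.
\end{proof}

\subsection{Incomplete vector fields}\label{subsec: tame}
From here on $\Omega$ is a smooth manifold and $\mu$ is a Borel probability measure on it, not necessarily smooth. We are also given a continuous function $\rho:\Omega\to(0,\infty)$ and a constant $C_0$ such that, for every $\vre>0$,
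\begin{equation}\label{eq: standing}
\{\rho\ge\vre\}\ \text{is compact}\qquad\text{and}\qquad\mu(\{\rho\le\vre\})\le C_0\vre^2 .
\end{equation}

Let $V$ be a smooth vector field with local flow $\Phi_t$. We say that $V$ is \emph{tame with constant $L$} if each $\Phi_t$ preserves $\mu$, as a map from its domain onto its image, and $|\rho(\Phi_tx)-\rho(x)|\le L|t|$ whenever $\Phi_tx$ is defined. A finite-dimensional space of vector fields is \emph{tame} if its elements are tame, with constants bounded on bounded sets. By \S\ref{sec: prelims}, the fields $(A,v)$ with $v\in\RR_\LL$ form a tame space for $(\Omega,\mu,\rho)=(\HH,m_\LL,\sys)$.

\begin{lem}\label{lem: tube}
Let $V$ be tame with constant $1$ and let $0<\vre\le T$. Let $O(T,\vre)$ be the set of points whose trajectory is defined on $[-T,T]$ and stays in $\{\rho>2\vre\}$ during that time. Then $O(T,\vre)$ is open and
\[
\mu\big(\Omega\smallsetminus O(T,\vre)\big)\le 27\,C_0\,T\vre .
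\]
Consequently, almost every trajectory of a tame vector field is defined for all time.
\end{lem}

\begin{proof}
The set is open because the local flow is continuous and has an open domain. A trajectory can be continued as long as it stays in the compact set $\{\rho\ge2\vre\}$. So if $x\notin O(T,\vre)$, there is $t\in[-T,T]$ for which $\Phi_tx$ is defined and $\rho(\Phi_tx)\le2\vre$. Rounding $t$ towards zero, we find an integer $j$ with $|j|\le T/\vre$ for which $\Phi_{j\vre}x$ is defined and lies in $\{\rho\le3\vre\}$. There are at most $3T/\vre$ such integers, and each accounts for a set of measure at most $9C_0\vre^2$. For the last assertion, rescale the vector field and let $\vre\to0$ with $T$ fixed.
\end{proof}

A tame vector field therefore generates a measure-preserving flow on a conull set.

By a \emph{test function} we mean a smooth complex function with compact support. The test functions supported in an open set $O$ are dense in $L^2(O,\mu)$. Suppose $\varphi$ is a test function and $\Phi_{-t}$ is defined on $\supp\varphi$. Then $\varphi\circ\Phi_t$, extended by zero, is a test function supported in $\Phi_{-t}(\supp\varphi)$, and it depends smoothly on $t$. Differentiating the invariance of $\mu$, we see that tame vector fields are skew-symmetric on test functions.

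\begin{lem}\label{lem: weak}
Let $V$ be tame. A function $f\in L^2(\mu)$ is invariant under the flow of $V$ if and only if $\ip{V\varphi}{f}=0$ for all test functions $\varphi$. In particular, the elements of a tame space whose flows fix $f$ form a linear subspace.
\end{lem}

\begin{proof}
If $f$ is invariant then $\ip{\varphi\circ\Phi_t}{f}$ is constant, and we differentiate at $t=0$. Conversely, fix $t>0$ and let $\varphi$ be a test function supported in the domain of $\Phi_{-t}$, which is open and conull. For $s\in[0,t]$ the function $\varphi\circ\Phi_s$ is a test function, and
\[
\frac{d}{ds}\ip{\varphi\circ\Phi_s}{f}=\ip{V(\varphi\circ\Phi_s)}{f}=0 .
\]
Hence $\ip{\varphi}{f\circ\Phi_{-t}}=\ip{\varphi}{f}$ for a dense set of $\varphi$, and $f\circ\Phi_{-t}=f$.
\end{proof}

\section{Invariant functions for a pencil of flows}\label{sec: pencil}

Let $V_1,V_2$ be commuting vector fields on $\Omega$ which span a tame space. Their flows are not assumed to commute. Let $\T=\R/2\pi\Z$, and give $M=\Omega\times\T$ the measure $\mu\times d\theta/2\pi$. On $M$ we have the commuting vector fields
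\[
X=\cos\theta\,V_1+\sin\theta\,V_2,\qquad Y=-\sin\theta\,V_1+\cos\theta\,V_2 .
\]
Regard $\rho$ as a function on $M$. After multiplying it by a constant and adjusting $C_0$, we may assume that $\cos\theta\,V_1+\sin\theta\,V_2$ is tame with constant $1$ for each $\theta$. Then $X$ is tame with constant $1$ on $M$. In this section $\Phi_t$ denotes its flow.

\begin{thm}\label{thm: pencil}
Let $F\in L^\infty(M)$ be invariant under the flow of $X$. Then for every test function $\varphi$ on $\Omega$,
\[
\ip{V_1\varphi}{F(\cdot,\theta)}=\ip{V_2\varphi}{F(\cdot,\theta)}=0\qquad\text{for a.e.\ }\theta .
\]
\end{thm}

As explained in the introduction, the proof adapts the method of \cite{O1}. It combines an inequality for smooth functions with a suitable smoothing of $F$.

\subsection{An energy inequality}
For a function $h$ on $M$, let $h_n(x)=\frac1{2\pi}\int h(x,\theta)e^{-in\theta}\,d\theta$ be its Fourier coefficients. Put $D=V_1-iV_2$ and $\Db=V_1+iV_2$. Then
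\begin{equation}\label{eq: CR}
X-iY=e^{i\theta}D,\qquad X+iY=e^{-i\theta}\Db .
\end{equation}
For a test function $h$ on $M$ this gives
\begin{equation}\label{eq: modes}
2(Xh)_n=Dh_{n-1}+\Db h_{n+1},\qquad -2i(Yh)_n=Dh_{n-1}-\Db h_{n+1}.
\end{equation}
For test functions $\varphi,\psi$ on $\Omega$ we have
\begin{equation}\label{eq: adjoint}
\ip{D\varphi}{\psi}=-\ip{\varphi}{\Db\psi},\qquad \|D\varphi\|=\|\Db\varphi\| .
\end{equation}
The first identity is skew-symmetry. For the second, skew-symmetry and commutativity give $\ip{V_1\varphi}{V_2\varphi}=\ip{V_2\varphi}{V_1\varphi}$. This number is therefore real, and both squared norms equal $\|V_1\varphi\|^2+\|V_2\varphi\|^2$.

\begin{lem}\label{lem: energy}
For every test function $h$ on $M$ and every $j\in\Z$,
\[
\|\Db h_j\|^2\le4\,\|Xh\|\,\|Yh\| .
\]
\end{lem}

\begin{proof}
Let $E_n=\|Dh_n\|^2=\|\Db h_n\|^2$. By \eqref{eq: modes},
\[
E_{n-1}-E_{n+1}=\operatorname{Re}\ip{Dh_{n-1}+\Db h_{n+1}}{Dh_{n-1}-\Db h_{n+1}}\le4\,\|(Xh)_n\|\,\|(Yh)_n\| .
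\]
Since $\sum_nE_n=\|Dh\|^2<\infty$, we have $E_n\to0$. Sum over $n=j+1,j+3,\dots$, and apply the Cauchy--Schwarz inequality and Parseval's identity.
\end{proof}

\subsection{Smoothing an invariant function}

\begin{lem}\label{lem: smoothing}
Let $F$ be as in Theorem \ref{thm: pencil}. There is a constant $C$ with the following property. For every $\delta\in(0,1)$ and all sufficiently small $\vre>0$, depending on $\delta$, there is a test function $h=h^{\delta,\vre}$ on $M$ with
\[
\|h-F\|\le C\delta,\qquad \|Xh\|\le\frac{C\vre}{\delta},\qquad \|Yh\|\le\frac{C\delta}{\vre},\qquad \|(X+iY)Xh\|\le\frac C\delta .
\]
\end{lem}

\begin{proof}
Below, implied constants are independent of $\delta$ and $\vre$. Assume $\vre\le\delta$, and set $T=\delta^2/\vre$, so that $T\ge\vre$.

We first average along the flow. By Lemma \ref{lem: tube}, the open set $O=O(T,\vre)\subset M$ associated with $X$ has complement of measure at most $27C_0\delta^2$. Since $F$ is bounded, there is a test function $b$ supported in $O$ with $\|b-F\|\ll\delta$. Put
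\[
B=\frac1{2T}\int_{-T}^Tb\circ\Phi_t\,dt .
\]
By the definition of $O$, this is a test function supported in $\{\rho>2\vre\}$. Since $F$ is invariant,
\[
B-F=\frac1{2T}\int_{-T}^T(b-F)\circ\Phi_t\,dt,\qquad XB=\frac{(b-F)\circ\Phi_T-(b-F)\circ\Phi_{-T}}{2T}.
\]
Therefore
\begin{equation}\label{eq: B}
\|B-F\|\ll\delta,\qquad\|XB\|\ll\frac\delta T=\frac\vre\delta .
\end{equation}

Next we convolve at scale $\vre$. For $a\in\R^2$, let $\tau_a$ be the time-one map of $a_1V_1+a_2V_2$, acting on $M$ with $\theta$ fixed. It is defined wherever $\rho>|a|$. Let $\varphi$ be a test function supported in $\{\rho>2\vre\}$, and let $|a|\le\vre$. Then $\varphi\circ\tau_a$ is a test function with the same norm as $\varphi$. Because $V_1$ and $V_2$ commute, $\tau_a$ preserves each $V_l$ and $\partial(\tau_ax)/\partial a_l=V_l(\tau_ax)$, wherever $\tau_a$ is defined. Thus
\begin{equation}\label{eq: tau}
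V_l(\varphi\circ\tau_a)=(V_l\varphi)\circ\tau_a=\frac{\partial}{\partial a_l}(\varphi\circ\tau_a),\qquad l=1,2 .
\end{equation}
Fix a smooth probability density $\kappa$ supported in the open unit disc, and define
\[
S_\vre\varphi=\int_{\R^2}\vre^{-2}\kappa(a/\vre)\,\varphi\circ\tau_a\,da .
\]
This is again a test function. By \eqref{eq: tau}, $S_\vre$ commutes with $V_1$ and $V_2$, and hence with $X$ and $Y$. Minkowski's inequality and an integration by parts in $a$ give
\begin{equation}\label{eq: S}
\|S_\vre\varphi\|\le\|\varphi\|,\qquad\|XS_\vre\varphi\|+\|YS_\vre\varphi\|\ll\vre^{-1}\|\varphi\| .
\end{equation}

Let $h=S_\vre B$. Then $Xh=S_\vre XB$, so the second and fourth estimates follow from \eqref{eq: B} and \eqref{eq: S}. For the other two, choose a test function $\psi$, independent of $\vre$, with $\|\psi-F\|\le\delta$. For small $\vre$ it is supported in $\{\rho>2\vre\}$. Write $h=S_\vre(B-\psi)+S_\vre\psi$. Since $\|B-\psi\|\ll\delta$, we get from \eqref{eq: S} that
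\[
\|h-F\|\ll\delta+\|S_\vre\psi-\psi\|,\qquad\|Yh\|\ll\frac\delta\vre+\|Y\psi\| .
\]
For $\vre$ small enough, $\|S_\vre\psi-\psi\|\le\delta$ and $\|Y\psi\|\le\delta/\vre$.
\end{proof}

\subsection{Vanishing of the derivatives}

\begin{proof}[Proof of Theorem \ref{thm: pencil}]
By Lemma \ref{lem: weak}, $F$ is orthogonal to $X(e^{i(n+1)\theta}\varphi)$ for all $n\in\Z$ and all test functions $\varphi$ on $\Omega$. By \eqref{eq: modes} this reads
\begin{equation}\label{eq: recursion}
\ip{D\varphi}{F_{n+2}}+\ip{\Db\varphi}{F_n}=0 .
\end{equation}
Fix $j\in\Z$. We will show that $F_j$ has a weak derivative $p=\Db F_j$ in $L^2(\mu)$, and then that $p=0$.

\medskip
\textbf{Step 1: the derivative exists.}
Let $h=h^{\delta,\vre}$ be given by Lemma \ref{lem: smoothing}. By Lemma \ref{lem: energy},
\[
\|\Db h_j\|^2\le4\cdot\frac{C\vre}\delta\cdot\frac{C\delta}\vre=4C^2 .
\]
For each $\delta$, choose a sequence $\vre\to0$ along which $h_j$ and $\Db h_j$ converge weakly in $L^2(\mu)$. Call the limits $f_\delta$ and $p_\delta$. Then $\|f_\delta-F_j\|\le C\delta$ and $\|p_\delta\|\le2C$. By \eqref{eq: adjoint}, $\ip{\varphi}{p_\delta}=-\ip{D\varphi}{f_\delta}$ for all test functions $\varphi$ on $\Omega$. The $p_\delta$ are bounded and test functions are dense. So, as $\delta\to0$, the $p_\delta$ converge weakly to a function $p\in L^2(\mu)$ satisfying
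\begin{equation}\label{eq: p}
\ip{\varphi}{p}=-\ip{D\varphi}{F_j}\qquad\text{for all test functions }\varphi\text{ on }\Omega .
\end{equation}

\medskip
\textbf{Step 2: a formula for the derivative.}
Let $J=\{j,j+2,j+4,\dots\}$ and
\[
F^+=\sum_{n\in J}F_n\,e^{in\theta}\in L^2(M).
\]
For a test function $\psi$ on $M$, \eqref{eq: modes} gives
\[
2\ip{X\psi}{F^+}=\sum_{n\in J}\ip{D\psi_{n-1}}{F_n}+\sum_{n\in J}\ip{\Db\psi_{n+1}}{F_n}.
\]
Both series converge absolutely. By \eqref{eq: recursion} with $\varphi=\psi_{n+1}$, the term of index $n$ in the second series cancels the term of index $n+2$ in the first. Only $\ip{D\psi_{j-1}}{F_j}$ remains, and by \eqref{eq: p} it equals $-\ip{\psi_{j-1}}{p}$.

Take $\psi=(X+iY)h$. Then $\psi_{j-1}=\Db h_j$ by \eqref{eq: CR}, and we obtain
\begin{equation}\label{eq: key}
\ip{\Db h_j}{p}=-2\,\ip{(X+iY)Xh}{F^+}.
\end{equation}

\medskip
\textbf{Step 3: the derivative vanishes.}
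Fix $\delta$ and let $\vre\to0$ along the sequence chosen in Step 1. The functions $(X+iY)Xh$ have norm at most $C/\delta$. For each test function $\psi$ on $M$,
\[
\big|\ip{(X+iY)Xh}{\psi}\big|=\big|\ip{Xh}{(X-iY)\psi}\big|\le\frac{C\vre}\delta\,\|(X-iY)\psi\|\longrightarrow0 .
\]
So $(X+iY)Xh$ tends weakly to zero in $L^2(M)$, and \eqref{eq: key} gives $\ip{p_\delta}{p}=0$. Letting $\delta\to0$, we conclude that $\|p\|^2=0$.

\medskip
By \eqref{eq: p} we now have $\ip{D\varphi}{F_j}=0$ for every $j$. By \eqref{eq: recursion}, also $\ip{\Db\varphi}{F_j}=0$ for every $j$. Hence $\ip{V_l\varphi}{F_j}=0$ for $l=1,2$ and all $j$. That is, all Fourier coefficients of the bounded function $\theta\mapsto\ip{V_l\varphi}{F(\cdot,\theta)}$ vanish.
\end{proof}

\section{A Mautner phenomenon for Rel flows}\label{sec: Mautner}

Theorem \ref{thm: pencil} says nothing about an individual direction. It does so once the flows of the pencil are conjugate to each other.

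\begin{prop}\label{prop: Mautner}
Let $V_1,V_2$ be commuting vector fields on $\Omega$ which span a tame space. Suppose there is a smooth, complete, $\mu$-preserving flow $\{n_s\}$ on $\Omega$ such that
\[
(n_s)_*V_1=V_1+sV_2\qquad\text{for all }s\in\R .
\]
Then every eigenfunction of the flow of $V_1$ is invariant under the flow of $V_2$.
\end{prop}

\begin{proof}
Let $f$ be an eigenfunction with eigenvalue $\lambda$. Since $|f|$ is invariant, the truncations $f\cdot\mathbf 1_{\{|f|\le R\}}$ satisfy the same eigenvalue equation, and they converge to $f$ in $L^2$. So we may assume that $f$ is a bounded Borel function. The map $n_s$ conjugates the flow of $V_1$ to that of $V_1+sV_2$. Hence $f\circ n_{-s}$ is an eigenfunction of the latter flow, again with eigenvalue $\lambda$.

We absorb the eigenvalue into an additional circle. Let $\Omega'=\Omega\times\T$, with coordinates $(x,\alpha)$, the product measure, and the function $\rho(x)$. Then \eqref{eq: standing} still holds. The vector fields
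\[
V_1'=V_1-\lambda\frac{\partial}{\partial\alpha},\qquad V_2'=V_2
\]
commute and span a tame space. Define a bounded function on $\Omega'\times\T$ by
\[
F(x,\alpha,\theta)=\begin{cases}e^{i\alpha}f(n_{-\tan\theta}\,x)&\text{if }|\theta|<\pi/4,\\0&\text{otherwise.}\end{cases}
\]
For $|\theta|<\pi/4$ and $s=\tan\theta$ we have
\[
\cos\theta\,V_1'+\sin\theta\,V_2'=\cos\theta\,\Big(V_1+sV_2-\lambda\frac\partial{\partial\alpha}\Big).
\]
In time $t$, the flow of this field multiplies $f\circ n_{-s}$ by $e^{i\lambda t\cos\theta}$ and $e^{i\alpha}$ by $e^{-i\lambda t\cos\theta}$. By Fubini's theorem, $F$ satisfies the hypothesis of Theorem \ref{thm: pencil} for $V_1',V_2'$.

Let $\varphi$ be a test function on $\Omega$, and apply that theorem to the test function $e^{i\alpha}\varphi(x)$ on $\Omega'$. We get
\[
\ip{(V_2\varphi)\circ n_s}{f}=\ip{V_2\varphi}{f\circ n_{-s}}=0\qquad\text{for a.e.\ }s\in(-1,1).
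\]
The left side is continuous in $s$, so it vanishes at $s=0$. Lemma \ref{lem: weak} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: eigen}]
Write $v$ as in \eqref{eq: v}. Then $z_1,z_2\in Z_\LL$, and
\[
u_sv=v+s\,z_2\otimes e_1,\qquad u^-_sv=v+s\,z_1\otimes e_2 .
\]
Rel vector fields commute, and those in $\RR_\LL$ form a tame space. By \eqref{eq: conj}, Proposition \ref{prop: Mautner} applies to $V_1=(0,v)$, both with $n_s=u_s$ and with $n_s=u_s^-$. It shows that $f$ is invariant under the flows of $z_2\otimes e_1$ and $z_1\otimes e_2$.

In particular $f$ is an eigenfunction of these two flows. Since
\[
u^-_s(z_2\otimes e_1)=z_2\otimes e_1+s\,z_2\otimes e_2,\qquad u_s(z_1\otimes e_2)=z_1\otimes e_2+s\,z_1\otimes e_1,
\]
the same proposition shows that $f$ is invariant under the flows of $z_2\otimes e_2$ and $z_1\otimes e_1$. These four vectors span $\RR_v$. By Lemma \ref{lem: weak}, $f$ is invariant under $\Rel_w$ for every $w\in\RR_v$. The remaining assertions follow because $v\in\RR_v$.
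\end{proof}

\section{Proof of the main results}\label{sec: main}

We begin with strata. The following statement allows marked points and contains Theorem \ref{thm: strata}.

\begin{thm}\label{thm: marked}
Let $\HH$ be a connected component of $\HH(a_1,\dots,a_k)$, where $a_i\ge0$, and let $v\in\RR$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Rel_{tv}$ is weakly mixing on $(\HH,m_\HH)$;
\item[(b)] $\Rel_{tv}$ is ergodic on $(\HH,m_\HH)$;
\item[(c)] $v_i\ne v_j$ for some $i,j$ with $a_i,a_j>0$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (a) implies (b). If (c) fails, we can normalize $v$ so that $v_i=0$ whenever $a_i>0$. The flow then moves marked points on a fixed translation surface. The length of the shortest non-contractible loop on the closed surface is a continuous nonconstant invariant function, so (b) fails.

Assume (c). Then one of the vectors $z_1,z_2$ in \eqref{eq: v}, call it $z$, has different $i$-th and $j$-th coordinates. By Theorem \ref{thm: eigen}, every eigenfunction of $\Rel_{tv}$ is invariant under $\Rel_{tz}$. By Theorem \ref{thm: CW}(a), it is constant.
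\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
For $E\subset\RR_\LL$, let $\Inv(E)\subset L^2(m_\LL)$ be the space of functions invariant under the flows of all elements of $E$. Theorem \ref{thm: eigen}, applied to $v$, to $z_1\otimes e_1$ and to $z_2\otimes e_1$, together with Lemma \ref{lem: weak}, gives
\[
\Inv(v)=\Inv(\RR_v)=\Inv(Z_v\otimes e_1).
\]
The real Rel maps $\Rel_z$, $z\in Z_v$, form a group action. So there is a nonzero $z\in Z_v$ with
\begin{equation}\label{eq: same}
\Inv(z\otimes e_1)=\Inv(v).
\end{equation}
This is immediate if $\dim Z_v=1$, and follows from Lemma \ref{lem: generic} if $\dim Z_v=2$.

Apply Theorem \ref{thm: CW}(b) to $z$. If $\Rel_{tz}$ is mixing, then $\Inv(v)$ consists of constants. By Theorem \ref{thm: eigen} all eigenfunctions of $\Rel_{tv}$ lie in $\Inv(v)$, so (1) holds.

Otherwise we obtain a subspace $Z_1\subset Z_\LL$ whose complexification has closed leaves, such that for a.e.\ $q$ the leaf $\RR_1(q)$ has finite volume and is the closure of the $\Rel_{tz}$-trajectory of $q$. We claim that for a.e.\ $q$, the trajectories of $q$ under $\Rel_{tz}$ and $\Rel_{tv}$ have the same closure. Let $O\subset\LL$ be open. For either flow, the set of points whose trajectory meets $O$ is the union of the preimages of $O$ at rational times. Up to nullsets, it is therefore the smallest invariant set containing $O$. By \eqref{eq: same}, this set is the same for both flows up to a nullset. Letting $O$ range over a countable base proves the claim.

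Thus for a.e.\ $q$, the closure of $\{\Rel_{tv}(q):t\in\R\}$ is $\RR_1(q)$. In a period chart this leaf is contained in countably many translates of $\RR_1$. A segment in direction $v$ can lie in such a union only if $v\in\RR_1$. Hence $Z_v\subset Z_1$, and (2) holds.

Finally, the two cases exclude each other. In case (1) almost every trajectory is dense in $\LL$, whereas in case (2) it lies in a closed leaf of smaller dimension.
\end{proof}

\begin{remark}
For $\LL=\HH$ the proof of Theorem \ref{thm: eigen} uses no measure rigidity. If $k=2$ and $v\ne0$, or if $k=3$ and $v$ is not collinear, then $\RR_v=\RR$, and only the ergodicity of the full Rel foliation is needed to conclude. In connected strata such as $\HH(3,1)$ or $\HH(3,2,1)$ this is provided by \cite{W1}, and Theorem \ref{thm: strata} follows for these $v$ without Theorem \ref{thm: CW}.
\end{remark}

\section{Unipotent flows}\label{sec: unipotent}

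\begin{proof}[Proof of Theorem \ref{thm: unipotent}]
The case $A=0$ is Theorem \ref{thm: strata}. If $A\ne0$, we may conjugate by an element of $G$, and reverse time if necessary, so that $A=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Write $v$ as in \eqref{eq: v}. Suppose that the flow of $(A,v)$ has a nonconstant eigenfunction $f$, with eigenvalue $\lambda$. We may assume $\int f\,dm_\HH=0$.

\medskip
\textbf{Case 1: $z_2\ne0$.} Let $w=z_2\otimes e_1$. Since $Aw=0$, the fields $(A,v)$ and $(0,w)$ commute. By \eqref{eq: conj},
\[
(u_s)_*(A,v)=(A,v)+s\,(0,w).
\]
Proposition \ref{prop: Mautner} shows that $f$ is invariant under $\Rel_{tz_2}$. This contradicts Theorem \ref{thm: CW}(a).

\medskip
\textbf{Case 2: $z_2=0$.} Now $(s,t)\mapsto u_s\Rel_{tz_1}$ is a measure-preserving action of $\R^2$, and our flow is its restriction to the diagonal. Let $\Pi$ be the projection-valued spectral measure of this action on the functions of mean zero. The $G$-action is ergodic, so $\{u_s\}$ is mixing by the Howe--Moore theorem \cite{HM}. Hence $\Pi$ has no atoms.

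By \eqref{eq: conj}, for each $r\in\R$ the function $f\circ g_{-r}$ is an eigenfunction of the flow of $(e^{2r}A,\,e^rz_1\otimes e_1)$, with eigenvalue $\lambda$. It therefore lies in the range of $\Pi(\ell_r)$, where
\[
\ell_r=\{(\eta_1,\eta_2)\in\R^2:e^{2r}\eta_1+e^r\eta_2=\lambda\}.
\]
For $r\ne0$ the lines $\ell_r$ and $\ell_0$ meet in a single point, so $\ip{f\circ g_{-r}}{f}=0$. Letting $r\to0$ gives $f=0$, a contradiction.
\end{proof}

\end{document}
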